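\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Sha}{Sha}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\renewcommand{\bar}{\overline}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
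\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{On zero-cycles of del Pezzo surfaces of degree one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Colliot-Th\'el\`ene and Sansuc conjectured that the Brauer group decides
which local zero-cycles on a rational surface over a number field come from
global ones. Salberger proved this for conic bundles.

We prove the conjecture, unconditionally, for del Pezzo surfaces of degree
one and two which have a rational point, maximal Galois action, and at most
one node modulo each prime. These surfaces have Picard number one. The
global zero-cycles are obtained as Chern classes of sheaves of modules over
a quaternion algebra.
\end{abstract}

\section{Introduction}\label{sec:intro}

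Let $k$ be a number field and $X$ a smooth projective geometrically rational
surface over $k$. We write $A_0(X)$ for the Chow group of zero-cycles of
degree zero. The computation of this group divides into two problems:
\begin{itemize}
\item[(1)] Compute the local groups $A_0(X_v)$.
\item[(2)] Decide which families of local classes come from $A_0(X)$.
\end{itemize}
The first problem is solved by evaluating Brauer classes. This is one reason
for seeking symbolic generators of Brauer groups, as Manin \cite{Manin} and
Uematsu \cite{Uematsu} did for diagonal cubic surfaces; see Saito and Sato
\cite{SS} for such an application. For the second problem, Brauer classes
give a necessary condition. Colliot-Th\'el\`ene and Sansuc \cite{CTS81}
conjectured in 1981 that it is sufficient, and more precisely that
\begin{equation}\label{eq:conj}
0\to \Sha^1(k,S)\to A_0(X)\to\bigoplus_v A_0(X_v)\to
\Hom(H^1(k,\Pic(\bar X)),\Q/\Z)
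\end{equation}
is exact, where $S$ is the torus with character group $\Pic(\bar X)$.

Salberger \cite{Salberger} proved this conjecture for conic bundles over
$\P^1$. His method has since been extended to very general fibrations, see
\cite{HW}. Among surfaces with a rational point, his theorem leaves the
minimal del Pezzo surfaces of degree at most $3$ and Picard number one, which
have no conic fibration. Over global function fields, Tian \cite{Tian} has
treated rational surfaces by a geometric method with no known analogue over
number fields.

In this paper we study del Pezzo surfaces of degree $1$ and $2$. The Galois
group acts on $\Pic(\bar X)$ through the Weyl group $W$ of type $E_8$ or
$E_7$. We say that the action is \emph{maximal} if its image is $W$. This is
the case for a general surface, and then both ends of \eqref{eq:conj} vanish.
The local Brauer groups and the groups $A_0(X_v)$ need not vanish, so the
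conjecture predicts the existence of nontrivial global cycles.

We say that $X$ has \emph{at worst nodal reduction} at a finite place $v$ if
$X_v$ has a flat projective model over $\cO_v$ whose geometric special fibre
is a del Pezzo surface which is smooth or has a single ordinary double point.
The model is not assumed to be regular. A \emph{conic class} is an element
$f\in\Pic(\bar X)$ with $f^2=0$ and $f\cdot K_X=-2$. Our main result is:

\begin{thm}\label{thm:main}
Let $X$ be a del Pezzo surface of degree $1$ or $2$ over $k$ with maximal
Galois action and with $X(k)\neq\emptyset$. Then the map
\[
 A_0(X)\to\bigoplus_v A_0(X_v)
\]
is injective. Let $v$ be a place and $G_v\subset W$ its decomposition group.

{\rm(1)} If $v$ is archimedean, or if $X$ has at worst nodal reduction at
$v$, then the image contains the summand $A_0(X_v)$.

{\rm(2)} Let $p$ be a prime number. If a Sylow $p$-subgroup of $G_v$ has
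order $2$ or fixes a conic class, then the image contains the $p$-primary
part of this summand.
\end{thm}

The assumption $X(k)\neq\emptyset$ is automatic in degree $1$.

\begin{cor}\label{cor:main}
Let $X$ be as in Theorem {\rm\ref{thm:main}}, with at worst nodal reduction
at all finite places. Then the sequence \eqref{eq:conj} is exact, and
$A_0(X)\cong\bigoplus_vA_0(X_v)$.
\end{cor}

We do not prove the conjecture for all rational surfaces. The hypotheses on
the Galois action and on the reduction are both used; see Remark
\ref{rem:limits}. The case of a conic class in (2) is an easy consequence of
Salberger's theorem. The other cases rest on the following result, which has
neither hypothesis. It says that a zero-cycle killed by a conic can be cut
into pieces supported at prescribed places.

\begin{thm}\label{thm:cut}
Let $X$ be a smooth projective geometrically rational surface over $k$ with
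$X(k)\ne\emptyset$. Let $Q$ be a quaternion algebra over $k$, and let
$z\in A_0(X)$ vanish over the function field of the conic of $Q$. Let $R$ be
a set of places of even cardinality at which $Q$ is ramified. Then there
exists $z'\in A_0(X)$ such that
\[
 z'_v=z_v\quad(v\in R),\qquad z'_v=0\quad(v\notin R).
\]
\end{thm}

To see the use of this, take a local class at $v$. It becomes global over a
suitable extension in which $v$ splits completely. It then appears at every
place above $v$, and the norm multiplies it by the degree of the extension,
which we cannot control. Theorem \ref{thm:cut} allows us to keep only one
place above $v$ before taking the norm.

The proof of Theorem \ref{thm:cut} combines several known devices. These are
Quillen's description of the $K$-theory of a conic \cite{Quillen}, the
removal of obstructions by elementary modifications, as in the theory of
moduli of sheaves \cite{HL} and in de Jong's work on the period-index problem
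\cite{deJong}, and the approximation of divisors on a curve, as in \cite{KS}
and \cite{Salberger}.

The paper is organized as follows. In \S\ref{sec:cycles} we express local
zero-cycles by symbols. In \S\ref{sec:curves} we prove two approximation
lemmas for curves. We prove Theorem \ref{thm:cut} in \S\ref{sec:conic}, and
Theorem \ref{thm:main} in \S\ref{sec:maximal}.

\begin{notation}
All ground fields have characteristic zero. For a variety $V$ over a field
$F$ we put $\bar V=V\times_F\bar F$. For a place $v$ of a number field, the
subscript $v$ denotes base change to the completion. A local field is such a
completion. For a quaternion algebra $A$, we denote its conic by $C_A$ and,
over a number field, its set of ramified places by $\Ram(A)$. The norm of a
zero-cycle is its push-forward along a finite extension of the ground field.
\end{notation}

\section{Preliminaries of zero-cycles on rational surfaces}\label{sec:cycles}

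Let $X$ be a smooth projective geometrically rational surface over a field
$F$, with a point $o\in X(F)$. Put $P=\Pic(\bar X)$ and $S=\Hom(P,\G_m)$. The
intersection form is unimodular, so $S=P\otimes\G_m$. Let $\cT\in H^1(X,S)$
be the universal torsor which is trivial at $o$. Evaluating $\cT$ at closed
points and taking corestrictions gives a homomorphism
\[
 \Phi\colon A_0(X)\to H^1(F,S),
\]
which commutes with field extensions and with norms.

\begin{prop}[\cite{Bloch}, \cite{CTS81}, \cite{CT83}]\label{prop:phi}
{\rm(1)} The map $\Phi$ is injective, for any field $F$.

{\rm(2)} If $F$ is a local field, an element of $A_0(X)$ which is orthogonal
to $\Br(X)$ is zero.
\end{prop}

The claim (2) follows from (1) and the local duality between $H^1(F,S)$ and
the finite group $H^1(F,P)=\Br(X)/\Br(F)$.

Let $m\in P$ be a nonzero element such that $\Z m$ is Galois stable. Put
$T_m=\Z m\otimes\G_m$. The inclusion $\Z m\subset P$ induces
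\[
 m_*\colon H^1(F,T_m)\to H^1(F,S).
\]
We call the classes $m_*(a)$ \emph{symbols}. If $m$ is invariant, then
$H^1(F,T_m)=0$. Otherwise $T_m$ is the norm one torus of a quadratic
extension $F'/F$, and $H^1(F,T_m)=\Br(F'/F)$. Thus $a$ is the class of a
quaternion algebra, and $a$ vanishes over every field which splits this
algebra.

In the rest of this section $X$ is a del Pezzo surface of degree $1$ or $2$.
A \emph{root} is an element $\delta\in K_X^\perp$ with $\delta^2=-2$, and its
reflection is $s_\delta(x)=x+(x\cdot\delta)\delta$. A base of the root system
is a basis of the lattice $K_X^\perp$. We recall that the pointwise
stabilizer in $W$ of a subspace of $P\otimes\R$ is generated by the
reflections in the roots orthogonal to it, and that a base of these roots
extends to a base of the whole system. We call $m\in P$ \emph{elementary} if
\[
 m=\delta_1+\dots+\delta_j\qquad(j\ge1)
\]
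for mutually orthogonal roots which span a primitive sublattice of $P$. Every
root is elementary.

\begin{lem}\label{lem:node}
Let $F$ be a $p$-adic field, and assume that $X$ has at worst nodal
reduction. Then either $A_0(X)=0$, or there is a root $\delta$ with $\Z\delta$
Galois stable such that $\Phi(A_0(X))\subset\delta_*H^1(F,T_\delta)$.
\end{lem}

\begin{proof}
Let $\cX/\cO_F$ be the model, $\bar X_0$ its geometric special fibre, and
$P_0=\Pic(\bar X_0)$. We have $H^i(\bar X_0,\cO)=0$ for $i=1,2$. Hence line
bundles lift uniquely, and $P_0$ is the Picard group of $\cX$ over the strict
henselization of $\cO_F$. We get an equivariant map $P_0\to P$ which
preserves intersection numbers and whose image contains $K_X$. The inertia
group acts trivially on $P_0$.

If $\bar X_0$ is smooth, then $P_0=P$. Otherwise $P_0$ is the orthogonal
complement of the $(-2)$-curve in the Picard group of the minimal resolution
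of $\bar X_0$. So $P_0$ has corank one in $P$ and discriminant $\pm2$. It is
therefore primitive in $P$, and $P_0=\delta^\perp$ for a root $\delta$.
Putting $S_0=\Hom(P_0,\G_m)$, we then have an exact sequence
\[
 1\to T_\delta\to S\to S_0\to1 .
\]

In both cases it suffices to show that $\Phi(A_0(X))$ maps to zero in
$H^1(F,S_0)$. The torus $S_0$ extends to a torus $\cS_0$ over $\cO_F$. By the
Leray spectral sequence for $\cX/\cO_F$, which has the section $o$, there is
an $\cS_0$-torsor on $\cX$ which is trivial along $o$ and whose type is the
identity of $P_0$. Its generic fibre is the image of $\cT$. Its value at a
closed point $x\in X$ comes from $H^1(\cO_{F(x)},\cS_0)$, and this group is
zero by Lang's theorem.
\end{proof}

\begin{lem}\label{lem:two}
Let $F$ be a local field whose Galois group acts on $P$ through a group
$\{1,g\}$ of order $2$. Then every nonzero element of $H^1(F,S)$ is a symbol
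$m_*(a)$ with $m$ elementary and $gm=-m$.
\end{lem}

\begin{proof}
Let $T$ be the norm one torus of the splitting field, $a$ the nonzero element
of $H^1(F,T)\cong\Z/2\Z$, and $\Lambda=\Ker(1+g)=\Hom_F(T,S)$. The module $P$
is a direct sum of trivial, sign and regular representations. Hence the
homomorphism
\[
 \Lambda/2\Lambda\to H^1(F,S);\quad m\mapsto m_*(a)
\]
is surjective. It remains to find an elementary vector in each nonzero class
of $\Lambda/2\Lambda$.

The element $g$ fixes $\Lambda^\perp$, so it is a product of reflections in
roots of $\Lambda$. These roots therefore span $\Lambda\otimes\R$, and a base
$(\delta_i)$ of them is a basis of $\Lambda$. We now use a familiar game on
the Dynkin diagram (cf.\ \cite{Reeder}). Write a nonzero class as
$\sum_{i\in J}\delta_i$. The diagram is a forest. So if two vertices of $J$
are adjacent, some $i\in J$ has exactly one neighbour in $J$, and
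$s_{\delta_i}$ replaces $J$ by $J\setminus\{i\}$. After finitely many such
moves we reach a sum of mutually orthogonal simple roots, which is
elementary. The reflections preserve $\Lambda$ and the set of elementary
vectors, so the lemma follows.
\end{proof}

\begin{lem}\label{lem:weyl}
{\rm(1)} If $H\subset W$ is the stabilizer of an element of $P$, then
$H^1(H,P)=0$.

{\rm(2)} A class in $H^2(W,P)$ which vanishes on every subgroup generated by
a reflection is zero.
\end{lem}

\begin{proof}
(1) The group $H$ is generated by reflections $s_{\delta_i}$, where the
$\delta_i$ form part of a base. A cocycle $c$ satisfies
$c(s_{\delta_i})=a_i\delta_i$ with $a_i\in\Z$. The $\delta_i$ are a basis of
a primitive sublattice, so there is $t\in P$ with $t\cdot\delta_i=a_i$ for
all $i$. Then $c$ is the coboundary of $t$.

(2) We have $H^2(W,P)=H^1(W,P\otimes\Q/\Z)$. By the assumption, a cocycle
representing the class satisfies $c(s_{\delta_i})=\delta_i\otimes a_i$ with
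$a_i\in\Q/\Z$ for all simple roots $\delta_i$. We conclude as in (1).
\end{proof}

\section{Preliminaries of curves over number fields}\label{sec:curves}

In this section $k$ is a number field. A rational curve over $k_v$ cannot in
general be approximated by a rational curve over $k$. The first lemma gives a
substitute of higher genus.

\begin{lem}\label{lem:curve}
Let $Z$ be a smooth projective geometrically integral variety over $k$,
$x^+,x^-\in Z(k)$, $R$ a finite set of places and $N\geq1$. Assume that for
each $v\in R$ there is a morphism $\P^1_{k_v}\to Z_v$ sending $0$ to $x^+$
and $\infty$ to $x^-$. Then there are a smooth projective geometrically
integral curve $\Gamma$ over $k$, a morphism $\Gamma\to Z$, and points
$p^\pm\in\Gamma(k)$ above $x^\pm$, such that
\[
 p^+-p^-\in N\Pic(\Gamma_v)\qquad\text{for all }v\in R .
\]
\end{lem}

\begin{proof}
We may assume $r=\dim Z\ge1$. Put $Z'=Z\times\P^1$, $p^+=(x^+,0)$ and
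$p^-=(x^-,\infty)$. Let $t$ be the coordinate on $\P^1$, and fix a projective
embedding of $Z'$ and a large integer $d$. Let $A$ be the affine space over
$k$ of $r$-tuples $f$ of sections of $\cO_{Z'}(d)$ vanishing at $p^\pm$. We
write $\Gamma_f$ for the zero scheme of $f$. By Bertini's theorem and the
connectedness theorem, $\Gamma_f$ is a smooth geometrically integral curve
for $f$ in a dense open subset of $A$. By weak approximation, it suffices to
find, for each $v\in R$, a non-empty $v$-adic open subset of $A(k_v)$ on which
$\Gamma_f$ is a curve, smooth at $p^\pm$, and $\cO(p^+-p^-)$ is an $N$-th
power.

Let $\Delta\cong\P^1_{k_v}$ be the graph of the given morphism, and $I$ its
ideal in $Z'_v$. As $d$ is large, $I(d)$ is globally generated, its sections
surject onto those of $(I/I^2)(d)$, and the latter bundle is a sum of $r$
line bundles of positive degree. An $r$-tuple $f$ of sections of $I(d)$ has a
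determinant, which is a section of $\det((I/I^2)(d))$ on $\Delta$. Consider
the condition:
\begin{quote}
the zeros $a$ of $\det f$ are simple and $k_v$-rational, and
$t(a)\in(k_v^*)^N$.
\end{quote}
It is open for the $v$-adic topology. It is satisfied by some $f$, because we
may take the image of $f$ in $(I/I^2)(d)$ to be a diagonal matrix with
prescribed zeros. By Bertini's theorem we may choose $f$ satisfying this
condition and such that $\Gamma_f\setminus\Delta$ is a smooth curve.

Near a point of $\Delta$ where $\det f\neq0$, the scheme $\Gamma_f$ equals
$\Delta$. At a simple zero of $\det f$ it has a node, with $\Delta$ as one
branch. Thus $\Gamma_f=\Delta\cup\Delta'$ is a geometrically connected nodal
curve, smooth at $p^\pm$. The line bundle $\cO(p^+-p^-)$ is trivialized by
$t^{-1}$ on $\Delta$ and by $1$ on $\Delta'$. Its gluing constants are the
$t(a)$, which are $N$-th powers. So it is the $N$-th power of an element of
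$\Pic^0(\Gamma_f)$.

Over a Zariski neighbourhood of $f$ in $A_v$, the curves are nodal. Their
relative $\Pic^0$ is a smooth separated group scheme
(\cite{BLR}, 9.4, Theorem 1), and $\cO(p^+-p^-)$ is a section of it.
Multiplication by $N$ is \'etale. By the implicit function theorem, the value
of this section is divisible by $N$ at all $k_v$-points close to $f$. The
curves have the smooth rational point $p^+$, so $k_v$-points of $\Pic^0$ are
represented by line bundles. This completes the proof.
\end{proof}

\begin{lem}\label{lem:split}
Let $B$ be a quaternion algebra and $\Gamma$ a smooth projective
geometrically integral curve over $k$. Let $D\in\Pic(\Gamma)$ lie in
$2\Pic(\Gamma_v)$ for all $v\in\Ram(B)$. Then $D$ is in the image of
$\CH_0(C_B\times\Gamma)\to\Pic(\Gamma)$.
\end{lem}

\begin{proof}
A closed point whose residue field splits $B$ is in the image. Adding a large
even multiple of such a point, we may assume $D_v=2D'_v$ with $D'_v$ very
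ample for all $v\in\Ram(B)$, and $D$ very ample. Take a quadratic extension
$k'_v/k_v$, and a general member of $|D'_v|$ over $k'_v$. Its norm is a
reduced member of $|D_v|$, all of whose points have even degree over $k_v$.
This property is open in the projective space $|D|(k_v)$. By weak
approximation, $D$ is represented by a reduced effective divisor whose
residue fields have even local degree at all places above $\Ram(B)$. Such
fields split $B$.
\end{proof}

\section{The case of zero-cycles killed by a conic}\label{sec:conic}

This section is devoted to Theorem \ref{thm:cut}. For a quaternion algebra
$A$, an \emph{$A$-module} on $X$ means a coherent right module over
$\cO_X\otimes A$. It is called locally free if it is so over $\cO_X$. We
write $K_0(X,A)$ for the Grothendieck group of $A$-modules. As $X$ is smooth,
this is also the Grothendieck group of locally free $A$-modules.

Let $k'/k$ be a finite extension which splits $A$, and $\pi\colon X_{k'}\to X$
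the projection. The simple right $A_{k'}$-module $U_{k'}$ has dimension $2$
over $k'$. For a coherent sheaf $F$ on $X_{k'}$, we define an $A$-module
\[
 F[A]=\pi_*(F\otimes_{k'}U_{k'}).
\]
On $C_A$ there is a vector bundle $\cU_A$ with endomorphism algebra $A$,
which is geometrically $\cO(-1)^{\oplus2}$ (\cite{Quillen}, \S8). By the
canonical involution of $A$, we may regard it as a left or as a right module.

\begin{proof}[Proof of Theorem {\rm\ref{thm:cut}}]
We may assume $R\neq\emptyset$. Let $B$ be the quaternion algebra with
$\Ram(B)=R$. Since $R\subset\Ram(Q)$, every finite extension of $k$ which
splits $Q$ also splits $B$. Choose a quadratic extension $l/k$ in which the
places of $R$ split and those of $\Ram(Q)\setminus R$ do not. Then
\[
 Q_l\cong B_l,\qquad l\subset k_v\quad(v\in R).
\]

The proof has four steps. In Step 1, we turn the vanishing of $z$ over
$k(C_Q)$ into a relation between $Q$-modules, and transfer these modules to
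$B$. In Step 2, we join the resulting $B$-modules by a line defined over $l$.
In Step 3, we put this line in a smooth parameter space over $k$, and replace
it by a curve over $k$. In Step 4, we obtain $z'$ from points of this curve
whose residue fields split $B$.

{\bf Step 1.} Let $[z]\in K_0(X)$ be the class of $z$, and
$p\colon X\times C_Q\to X$ the projection. By the assumption, $p^*[z]$
vanishes in $K_0(X_{k(C_Q)})$. The localization sequence gives finitely many
closed points $c\in C_Q$ and vector bundles $F_c^\pm$ on $X_{k(c)}$ such that
\begin{equation}\label{eq:loc}
 p^*[z]=\sum_c i_{c*}\bigl([F_c^+]-[F_c^-]\bigr)\quad\text{in }K_0(X\times C_Q),
\end{equation}
where $i_c$ is the inclusion of the fibre over $c$. We apply to
\eqref{eq:loc} the two functors $Rp_*$ and $Rp_*(-\otimes\cU_Q)$. We have
$R\Gamma(C_Q,\cO)=k$ and $R\Gamma(C_Q,\cU_Q)=0$, and the fibre of $\cU_Q$ at
$c$ is the simple $Q_{k(c)}$-module. Hence
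\begin{align}
 \sum_c\bigl([\pi_*F_c^+]-[\pi_*F_c^-]\bigr)&=[z]\quad\text{in }K_0(X),
 \label{eq:untwisted}\\
 \sum_c\bigl([F_c^+[Q]]-[F_c^-[Q]]\bigr)&=0\quad\text{in }K_0(X,Q).
 \label{eq:twisted}
\end{align}
Each field $k(c)$ splits $Q$, and hence $B$. So we can define locally free
$B$-modules
\[
 E^\pm=\bigoplus_cF_c^\pm[B].
\]
Identify $Q_l$ with $B_l$. Up to isomorphism, the split algebra
$B\otimes k(c)\otimes l$ has only one module which is free of rank $2$ over
$k(c)\otimes l$. Therefore $F_c^\pm[Q]_l\cong F_c^\pm[B]_l$, and
\eqref{eq:twisted} gives
\begin{equation}\label{eq:overl}
 [E_l^+]=[E_l^-]\quad\text{in }K_0(X_l,B_l).
\end{equation}

{\bf Step 2.} By \eqref{eq:overl} and the definition of $K_0$, there are exact
sequences
\[
 0\to N_i'\to N_i\to N_i''\to0\qquad(i\in I\sqcup J)
\]
of locally free $B_l$-modules, finite in number, such that
$E^+_l\oplus V_0\cong E^-_l\oplus V_1$, where
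\[
 V_0=\bigoplus_{i\in I}(N_i'\oplus N_i'')\oplus\bigoplus_{i\in J}N_i,\qquad
 V_1=\bigoplus_{i\in I}N_i\oplus\bigoplus_{i\in J}(N_i'\oplus N_i'').
\]
Multiply the extension classes by $t$ for $i\in I$ and by $1-t$ for $i\in J$.
This gives a locally free family $V_t$ over $\A^1_l$ with fibres $V_0$ and
$V_1$ at $0$ and $1$. Let $V$ be the direct image of $V_0$ on $X$. Then
$V_l=V_0\oplus V_0^\sigma$, where $\sigma$ generates $\Gal(l/k)$. Put
\[
 M^\pm=E^\pm\oplus V\oplus(\cO_X\otimes B)^{\oplus2},\qquad
 \cM=E^-_l\oplus V_t\oplus V_0^\sigma\oplus(\cO\otimes B)^{\oplus2}.
\]
The modules $M^\pm$ are defined over $k$. The module $\cM$ on $X\times\A^1_l$
is locally free, with fibres $M^-_l$ at $0$ and $M^+_l$ at $1$.

{\bf Step 3.} For a finite reduced subscheme $Y\subset X$ and a surjection of
$B$-modules $q\colon M\to\cO_Y\otimes B$, we write $M_q=\Ker q$.

\begin{lem}\label{lem:unobstructed}
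There are $Y$ and surjections $q^\pm\colon M^\pm\to\cO_Y\otimes B$, all
defined over $k$, such that $\Ext^2_B(M^\pm_{q^\pm},M^\pm_{q^\pm})=0$.
\end{lem}

\begin{proof}
Let $M$ be $M^+$ or $M^-$. Under Morita equivalence over $\bar k$, it
corresponds to a vector bundle $G$ of rank at least $4$. A surjection $q$
corresponds to surjections $G(y)\to\bar k^2$ for $y\in Y(\bar k)$. Let $H_y$
be their kernels and $G_q\subset G$ the resulting subsheaf. By Serre duality,
$\Ext^2(G_q,G_q)$ is dual to $\Hom(G_q,G_q\otimes\omega_X)$. Taking double
duals embeds the latter group in
\[
 \{\varphi\in\Hom(G,G\otimes\omega_X)\mid
 \varphi(y)\text{ preserves }H_y\text{ for all }y\in Y(\bar k)\}.
\]
Since $H^0(\bar X,\omega_X)=0$, a nonzero $\varphi$ is not scalar at a general
point $y$. So $\varphi(y)$ does not preserve a general subspace of
codimension $2$. Each such choice of a new point and a subspace lowers the
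dimension of the displayed space, and finitely many choices make it zero.

Let $Y$ be the union of the Galois orbits of the points chosen for $M^+$ and
$M^-$. The surjections $q$ for which the displayed space is zero form a
non-empty Zariski open subset of the affine space
$\Hom_B(M,\cO_Y\otimes B)$. This subset has a $k$-point.
\end{proof}

Choose $n$ so large that $M^\pm_{q^\pm}(n)$ are globally generated and have no
higher cohomology. Choose surjections
\[
 \epsilon^\pm\colon (\cO_X(-n)\otimes B)^{\oplus b}\to M^\pm_{q^\pm}
\]
over $k$, with the same $b$. The two targets have the same Hilbert
polynomial. Let $\cQ$ be the scheme of $B$-module quotients of
$(\cO_X(-n)\otimes B)^{\oplus b}$ with this polynomial. It is projective over
$k$, and over $\bar k$ it is an ordinary Quot scheme by Morita equivalence.
The surjections $\epsilon^\pm$ define points $x^\pm\in\cQ(k)$. By Lemma
\ref{lem:unobstructed} and the choice of $n$, the obstruction groups
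$\Ext^1_B(\Ker\epsilon^\pm,M^\pm_{q^\pm})$ vanish. So $\cQ$ is smooth at
$x^\pm$ (\cite{HL}, Proposition 2.2.8).

Since $Y\times\A^1_l$ is affine, $q^-$ and $q^+$ are the fibres at $0$ and $1$
of a homomorphism $q\colon\cM\to\cO_{Y\times\A^1_l}\otimes B$. It is
surjective over an open neighbourhood $U\subset\A^1_l$ of $\{0,1\}$. Its
kernel $\cM_q$ is flat over $U$, with fibres $M^-_{q^-}$ and $M^+_{q^+}$ at
$0$ and $1$. By cohomology and base change, $\epsilon^-$ and $\epsilon^+$ are
the fibres of a homomorphism $(\cO(-n)\otimes B)^{\oplus b}\to\cM_q$. After
shrinking $U$, it is surjective, and it defines a morphism from $U$ to the
smooth locus of $\cQ$ which sends $0$ to $x^-$ and $1$ to $x^+$.

Thus $x^+$ and $x^-$ lie in the same connected component of this smooth
locus. The component has a $k$-point, so it is geometrically integral. Let
$Z$ be a smooth projective compactification of it. The morphism from $U$
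extends to $\P^1_l\to Z_l$. As $l\subset k_v$ for $v\in R$, we may apply Lemma
\ref{lem:curve}. We take for $N$ an even integer which kills
$\Br(X_v)/\Br(k_v)$ for all $v\in R$. We obtain a curve $\Gamma$ with points
$p^\pm\in\Gamma(k)$ such that
\begin{equation}\label{eq:div}
 p^+-p^-\in N\Pic(\Gamma_v)\qquad(v\in R).
\end{equation}
Since $\cQ$ is projective, the rational map $\Gamma\dashrightarrow\cQ$ is a
morphism. Hence there is a $B$-module $\cE$ on $X\times\Gamma$, flat over
$\Gamma$, with fibres $M^\pm_{q^\pm}$ at $p^\pm$.

{\bf Step 4.} The sheaf $\cE\otimes_B\cU_B$ on $X\times C_B\times\Gamma$ is
flat over $C_B\times\Gamma$. Its second Chern class $\gamma$ is a
correspondence, and it induces
\[
 \gamma_*\colon\CH_0(C_B\times\Gamma)\to\CH_0(X).
\]
By \eqref{eq:div} and Lemma \ref{lem:split}, there is a zero-cycle $y$ on
$C_B\times\Gamma$ whose image in $\Pic(\Gamma)$ is $p^+-p^-$. It has degree
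zero, so $\gamma_*y\in A_0(X)$. We claim that $z'=z+\gamma_*y$ has the
required property.

First let $v\notin R$. Then $(C_B)_v\cong\P^1$, so
$y_v=\{c\}\times(p^+-p^-)$ for a point $c\in C_B(k_v)$. The functor
$-\otimes_B\cU_B(c)$ is the Morita equivalence, and it sends $F[B]_v$ to
$(\pi_*F)_v$. In $K_0(X,B)$ we have
\[
 [M^+_{q^+}]-[M^-_{q^-}]=[E^+]-[E^-].
\]
By \eqref{eq:untwisted}, the fibres of $\cE\otimes_B\cU_B$ at $(c,p^+)$ and
$(c,p^-)$ therefore differ by $[z_v]$ in $K_0(X_v)$. The total Chern class of
$[z_v]$ is $1-z_v$. Hence $(\gamma_*y)_v=-z_v$, and $z'_v=0$.

Next let $v\in R$ and $\beta\in\Br(X_v)$. Correspondences between smooth
projective varieties act on Brauer groups, compatibly with the pairing with
zero-cycles (\cite{CTV}, Appendix). So
\[
 \langle\gamma_*y,\beta\rangle=\langle y,\gamma^*\beta\rangle .
\]
By the Leray spectral sequence, the map
$\Br(\Gamma_v)\to\Br((C_B\times\Gamma)_v)$ is surjective, and its kernel is
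generated by the constant class $B$. Let $\beta'\in\Br(\Gamma_v)$ map to
$\gamma^*\beta$. Since $N\beta$ is constant, so is $N\beta'$. By
\eqref{eq:div}, we can write $p^+-p^-=ND$ with $\deg D=0$, and we get
\[
 \langle y,\gamma^*\beta\rangle=\langle p^+-p^-,\beta'\rangle
 =\langle D,N\beta'\rangle=0 .
\]
Proposition \ref{prop:phi} (2) gives $(\gamma_*y)_v=0$, that is, $z'_v=z_v$.
This completes the proof of Theorem \ref{thm:cut}.
\end{proof}

As a consequence, we obtain a local-global principle for symbols.

\begin{cor}\label{cor:symbol}
Let $X$ be as in Theorem {\rm\ref{thm:cut}}, and let $\alpha=m_*(a)\in
H^1(k,S)$ be a symbol. If $\alpha_v\in\Phi(A_0(X_v))$ for all $v$, then there
is $z\in A_0(X)$ with $\Phi(z_v)=\alpha_v$ for all $v$.
\end{cor}

\begin{proof}
Let $Q$ be the quaternion algebra of $a$. We may assume $a\neq0$. For
$v\in\Ram(Q)$, write $\alpha_v=\Phi(z_v^+-z_v^-)$ with effective cycles
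$z_v^\pm$. Moving them on a smooth curve, we may take them reduced. Adding
general $k_v$-points to both, we may assume that they all have the same degree
$n\geq 1$.

Let $U$ be the variety of reduced effective zero-cycles of degree $n$ on $X$.
Pull back $\cT$ to the universal cycle, which is finite \'etale over $U$, and
let $\tau\in H^1(U,S)$ be its corestriction. Let $V$ be the $S$-torsor over
$U\times U$ with class $\mathrm{pr}_1^*\tau-\mathrm{pr}_2^*\tau-\alpha$. It is
smooth and geometrically integral, and $V(k_v)\neq\emptyset$ for
$v\in\Ram(Q)$. By a theorem of Moret-Bailly (\cite{MB}, Th\'eor\`eme 1.3), it
has a point over a finite extension $k_1/k$ in which all places of $\Ram(Q)$
split completely. Hence there is $z_1\in A_0(X_{k_1})$ with
$\Phi(z_1)=\alpha_{k_1}$.

The symbol $\alpha$ vanishes over $k_1(C_Q)$. By Proposition \ref{prop:phi}
(1), so does $z_1$. Let $R$ consist of one place of $k_1$ above each place of
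$\Ram(Q)$. It has even cardinality and is contained in $\Ram(Q_{k_1})$.
Theorem \ref{thm:cut} over $k_1$ gives a class which agrees with $z_1$ at the
places of $R$ and vanishes at all others. Its norm $z\in A_0(X)$ satisfies
$\Phi(z_v)=\alpha_v$ for $v\in\Ram(Q)$. At the remaining places both sides
are zero.
\end{proof}

\section{The case of maximal Galois action}\label{sec:maximal}

Let $X$ be as in Theorem \ref{thm:main}, and $L$ the splitting field of $P$,
so that $\Gal(L/k)=W$. Fix a place $v$ of $k$ and a place of $L$ above it,
with completion $L_v$ and decomposition group $G_v$. We call an element of
$A_0(X_v)$ \emph{global} if it is the localization of an element of $A_0(X)$
which vanishes at all other places.

\begin{prop}\label{prop:global}
Let $m\in P$ be elementary, and let $F$ be a field between $k_v$ and $L_v$
such that $\Gal(L_v/F)$ stabilizes $\Z m$. Let $\zeta\in A_0(X_F)$ satisfy
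$\Phi(\zeta)\in m_*H^1(F,T_m)$. Then the norm of $\zeta$ to $k_v$ is global.
\end{prop}

\begin{proof}
Let $H\subset W$ be the stabilizer of $\Z m$, $K=L^H$, and $w$ the place of
$K$ below the chosen place of $L$. Then $K_w\subset F$, and $T_m$ is defined
over $K$. The norm $\zeta_w$ of $\zeta$ to $K_w$ satisfies
$\Phi(\zeta_w)=m_*(a_w)$ for some $a_w\in H^1(K_w,T_m)$. We may assume
$a_w\neq0$.

Write $m=\delta_1+\dots+\delta_j$ as in the definition, and put
$g=s_{\delta_1}\cdots s_{\delta_j}$. This is an involution with $gm=-m$, and it
belongs to $H=\Gal(L/K)$. Since the $\delta_i$ span a primitive sublattice,
there is $m'\in P$ with $m'\cdot\delta_i=-1$ for all $i$. Then
\begin{equation}\label{eq:boundary}
 m=m'-gm'.
\end{equation}
By Chebotarev's theorem, $K$ has a finite place $u\neq w$ with decomposition
group $\{1,g\}$. Neither $u$ nor $w$ splits in the quadratic extension which
splits $T_m$. By class field theory, there is $a\in H^1(K,T_m)$ which is
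nonzero exactly at $w$ and $u$. Its component at $w$ is $a_w$.

By \eqref{eq:boundary}, the inclusion $\Z m\subset P$ factors through the
regular representation of $\{1,g\}$. So over $K_u$ the map $T_m\to S$ factors
through a quasi-trivial torus, and $m_*(a_u)=0$ by Hilbert's Theorem 90. Thus
the symbol $m_*(a)$ is $\Phi(\zeta_w)$ at $w$ and zero at every other place.

By Corollary \ref{cor:symbol} over $K$ and the injectivity of $\Phi$, there is
an element of $A_0(X_K)$ which is $\zeta_w$ at $w$ and zero elsewhere. Its
norm to $k$ is the required class.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
By Proposition \ref{prop:phi}, the kernel of
$A_0(X)\to\bigoplus_vA_0(X_v)$ embeds in $\Sha^1(k,S)$. By global duality for
tori, the latter group is dual to the kernel of
$H^2(W,P)\to\prod_vH^2(G_v,P)$. Every cyclic subgroup of $W$ is a
decomposition group, so this kernel is zero by Lemma \ref{lem:weyl} (2). This
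proves the injectivity.

Next we prove (2). Let $F\subset L_v$ be the fixed field of a Sylow
$p$-subgroup of $G_v$. Since $[F:k_v]$ is prime to $p$, every $p$-primary
element of $A_0(X_v)$ is the norm of some $\zeta\in A_0(X_F)$. If the Sylow
subgroup has order $2$, this norm is global by Lemma \ref{lem:two} and
Proposition \ref{prop:global}.

Suppose that the Sylow subgroup fixes a conic class. Let $H\subset W$ be the
stabilizer of this class, $K=L^H$, and $w$ the induced place, so that
$K_w\subset F$. As $X(k)\neq\emptyset$, the surface $X_K$ is a conic bundle
over $\P^1_K$. Moreover $H^1(K,P)=0$ by Lemma \ref{lem:weyl} (1). By
Salberger's theorem \cite{Salberger}, the sequence \eqref{eq:conj} is exact
for $X_K$. So some element of $A_0(X_K)$ equals the norm of $\zeta$ at $w$ and
vanishes elsewhere, and we take its norm to $k$.

Finally we prove (1). If $v$ is archimedean, then $G_v$ has order at most $2$,
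and this order kills $A_0(X_v)$. So the claim follows from (2). If $X$ has at
worst nodal reduction at $v$, the claim follows from Lemma \ref{lem:node} and
Proposition \ref{prop:global}, with $m=\delta$ and $F=k_v$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor:main}}]
The localization map is bijective by Theorem \ref{thm:main}. We have seen that
$\Sha^1(k,S)=0$, and $H^1(k,P)=0$ by Lemma \ref{lem:weyl} (1) applied to $K_X$.
\end{proof}

\begin{rem}
The local groups in Theorem \ref{thm:main} (1) can be nonzero when $X_v$ has
no conic fibration.
\begin{enumerate}
\item If $v$ is real and $X(k_v)$ has $s\ge1$ connected components, then
$A_0(X_v)\cong(\Z/2\Z)^{s-1}$ by \cite{CTI}. Real del Pezzo surfaces of Picard
number one have $s=5$ in degree $1$ and $s=4$ in degree $2$.
\item Let $p$ be large, and let $w^2=f(x,y)$ be a split del Pezzo surface of
degree $2$ over $\Q_p$. Assume that the quartic $f$ is integral, has a single
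node modulo $p$, at the origin, and has no terms of degree less than $2$
modulo $p^3$. For a non-square unit $a$, the surface $w^2=af(x,y)$ has Picard
number one. Take primitive equations $\ell_1,\ell_2$ of two bitangents, of
which only the first passes through the node modulo $p$. The symbol
$\{a,\ell_1/\ell_2\}_2$ is unramified. It vanishes at points with general
reduction, and it is nonzero at points with $x,y\in p\Z_p$ where $\ell_1$ has
valuation $1$. Points of both kinds exist by Hensel's lemma. So $A_0$ has
order $2$.
\end{enumerate}
\end{rem}

\begin{rem}\label{rem:limits}
The same proofs apply to cubic surfaces with Galois group $W(E_6)$. They do
not give the conjecture in general, for two reasons.
\begin{enumerate}
\item A quaternion algebra ramifies at an even number of places. We used the
reflections in the Galois group to find a second place at which the symbol
vanishes. A smaller Galois group, such as that of a diagonal cubic surface,
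need not contain them.
\item With worse reduction there may be local classes which no conic kills,
for example classes of order $3$ or $4$. If $C_Q$ is replaced by a
Severi--Brauer variety of higher dimension, the right-hand side of
\eqref{eq:loc} involves subvarieties of positive dimension. We do not know how
to transfer such terms from $Q$ to $B$ in general.
\end{enumerate}
\end{rem}

\end{document}
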